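\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\bn}{\mathbf{n}}
\numberwithin{equation}{section}

\begin{document}

\title[Entire quantization of quadratic Poisson structures]{The quantization of a quadratic Poisson structure\\ is entire in the Planck constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deformation quantization turns a quadratic Poisson structure on $\C^n$ into a quadratic algebra over $\C[[\hbar]]$. In 2001 Kontsevich asked whether the relations of this algebra are entire functions of $\hbar$.

We prove that for his logarithmic formula they are, after a formal linear change of generators. Thus every quadratic Poisson structure has a canonical quantization at every complex value of $\hbar$ outside a discrete set.

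The main tool is a family of explicit graph formulae indexed by an integer $m$. They all define the same quantization, and the $m$-th one continues meromorphically to a ball of radius proportional to $\sqrt m$.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

\subsection{Formal and actual quantizations}
The explicit formulae of deformation quantization are sums over graphs. This holds for Kontsevich's formula \cite{Ko1} and for the two step formulae of Merkulov and Willwacher \cite{MW}. The number of graphs grows factorially, and the result is an algebra over $\C[[\hbar]]$. The classical examples, such as the quantum plane and Sklyanin's elliptic algebras, are much better: they exist for all complex $\hbar$, and their structure constants are exponentials and theta functions. One would like to know whether the general formula has the same global nature.

For quadratic Poisson structures this question has a precise form. Let $V$ be the space of linear functions on $\C^n$, and let $\Gr$ be the Grassmannian of subspaces of dimension $\binom n2$ in $V\ot V$. The star product $\star$ of a quadratic Poisson structure $\pi$ preserves degrees. The quantum algebra is generated by $V$ with relations
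$$
R_\pi=\ker\big(\star: (V\ot V)[[\hbar]]\to S^2V[[\hbar]]\big),
$$
and $R_\pi$ is a formal path in $\Gr$ starting at $\Lambda^2V$. In \cite[\S 2.3]{Ko3} Kontsevich conjectured that this series converges near zero. He then asked for much more: is the quantization map an entire function?

\subsection{Main results}
Throughout, $\star$ is the star product of Kontsevich's logarithmic formality morphism. It was proposed in \cite{Ko2}, constructed in \cite{ARTW}, and corresponds to the Knizhnik--Zamolodchikov associator \cite{RW}.

\subsubsection{\bf Theorem}\label{ThmA}
{\em For every quadratic Poisson structure $\pi$ on $\C^n$ there are a holomorphic map $R:\C\to \Gr$ and an element $g\in 1+\hbar\,\End(V)[[\hbar]]$ such that the Taylor expansion of $R$ at $0$ is $(g\ot g)R_\pi$.}

\smallskip

Holomorphic vector bundles on $\C$ are trivial. So the theorem says that the quantization of $\pi$ can be presented by $\binom n2$ quadratic relations which have entire coefficients and are linearly independent for every $\hbar$. For all but countably many $\hbar$ they define a Koszul algebra with the Hilbert series of a polynomial ring (\S\ref{Cor}).

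Theorem \ref{ThmA} is deduced from a statement which is explicit and uniform in $\pi$. Let $\cP$ be the space of all quadratic bivectors, and let $\|\pi\|$ be the sum of the absolute values of the coefficients of $\pi$. For each integer $m$ we define in \S\ref{propag} a $GL_n$-equivariant formal map $Q_m$ from $\cP$ to $\Gr$ by a sum over graphs.

\subsubsection{\bf Theorem}\label{ThmB}
{\em There is an absolute constant $c>0$ such that for all $n$ and all $m\geq 6$ the following holds.
\begin{itemize}
\item[(i)] The series $Q_m$ converges near $0$ and continues to a meromorphic map on the ball $\|\pi\|<c\sqrt m$.
\item[(ii)] If $\pi$ is Poisson, then $Q_m(\hbar\pi)=(g\ot g)R_\pi$ for some $g\in 1+\hbar\,\End(V)[[\hbar]]$.
\end{itemize}}

Two limitations should be kept in mind. The change of generators $g$ is only a formal series, so we make no claim about the convergence of $\star$ itself. We also do not treat the harmonic propagator of \cite{Ko1}; see \S\ref{open}.

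\subsection{Earlier work}
The closest published work known to us is that of Matviichuk, Pym and Schedler \cite{MPS}. Building on Hodge theoretic results of Lindberg and Pym, they compute the canonical quantization for a large class of deformations of toric brackets and verify convergence for that class. Convergent star products for special polynomial brackets are constructed in \cite{BS}. Artin approximation gives a convergent quantization of any quadratic bracket. It agrees with the canonical one only to finite order, and exists only for small $\hbar$.

Several ingredients of our proof are borrowed. The compatibility of quantization with Koszul duality is due to Shoikhet \cite{Sh} and to Calaque, Felder, Ferrario and Rossi \cite{CFFR,CFR}. Logarithmic propagators for two branes appear in \cite{Ro}. As in \cite{MW}, we exploit the freedom to change the propagator; ours are logarithmic derivatives of Weierstrass primary factors. Bounding a fermionic sum over graphs by Gram's inequality is standard in constructive field theory \cite{GK}. Meromorphic continuation by a compact transfer operator is modelled on Ruelle's method \cite{Ru}.

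\subsection{Structure of the paper}
In \S 2 we pass to the Koszul dual exterior algebra, define $Q_m$ and prove Theorem \ref{ThmB}(ii).

In \S 3 we rewrite the sum over graphs as a sum of determinants indexed by forests. Each vertex then contributes a factor of order $m^{-1/2}$. This estimate fails when vertices approach one of the three marked points of the half-plane, so we damp such configurations by a parameter $u$. We obtain convergence for large $\pi$ and small $u$.

In \S 4 we construct a compact transfer operator. It gives a meromorphic continuation to large $u$ and small $\pi$.

In \S 5 Levi's extension theorem combines these two regions and reaches large $\pi$ at the undamped value $u=1$. We then pass from arbitrarily large discs to the whole plane.

\subsection{Some notation}
Polyvector fields on $\C^n$ are polynomials in even variables $x^\alpha\in V$ and odd variables $\xi_\alpha\in V^*$. The monomials $x^\alpha x^\beta\xi_\gamma\xi_\delta$ form a basis $e_1,\dots,e_M$ of $\cP$. We write $\pi=\sum\pi_\nu e_\nu$, so that $\|\pi\|=\sum|\pi_\nu|$.

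The imaginary part of a point $z$ of the upper half-plane $\HH$ is $y_z$, or just $y$. The hyperbolic measure is $d\mu=y^{-2}d^2z$. We put
$$
\delta(z,w)=\frac{|z-w|}{|z-\bar w|},\qquad \rho(z,w)=\frac{2\sqrt{y_zy_w}}{|z-\bar w|},\qquad \delta^2+\rho^2=1 .
$$
In polar coordinates about $w$ the radial part of $d\mu(z)$ is $8\pi\delta(1-\delta^2)^{-2}d\delta$. Hence
\begin{equation}\label{small}
\int_\HH\frac{\rho^m}{\delta}\,d\mu(z)=8\pi\int_0^1(1-\delta^2)^{m/2-2}d\delta\leq \frac{C}{\sqrt m}\qquad (m\geq 6).
\end{equation}
The letter $C$ denotes absolute constants, and $C_m$ constants depending only on $m$.

\section{\bf Propagators and Koszul duality}

\subsection{Sums over graphs}
Suppose that each vertex $v$ of a finite set carries a point $z_v$ and a label $f_v\in\C[x,\xi]$. For a $1$-form $\theta(z,w)$ put
$$
D_\theta=\sum_{v\neq v'}\theta(z_v,z_{v'})\sum_\alpha\frac{\p}{\p\xi_{\alpha}^{(v)}}\frac{\p}{\p x^{\alpha}_{(v')}},\qquad
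\langle f_1,f_2,\dots\rangle_\theta=\mathrm{mult}\circ e^{D_\theta}(f_1\ot f_2\ot\cdots).
$$
Here $1$-forms anticommute with the $\xi_\alpha$, and $\mathrm{mult}$ multiplies the tensor factors. Expanding the exponential gives the usual sum over directed graphs without tadpoles, with the usual signs.

\subsection{A family of propagators}\label{propag}
For an integer $m\geq1$ set
$$
s(z,w)=\frac{z-\bar z}{w-\bar z},\qquad P_m(s)=\sum_{j=1}^{m-1}\frac{s^j}{j},
$$
$$
\om_m(z,w)=\frac{1}{2\pi i}\,d\big(\log(1-s)+P_m(s)\big)=\frac1{2\pi i}\,\frac{s^{m-1}ds}{s-1}.
$$
This form is invariant under the real affine group. Since $1-s^{-1}=(z-w)/(z-\bar z)$, we have
\begin{equation}\label{split}
\om_m(z,w)=\frac{s^m}{2\pi i}\big(d\log(z-w)-d\log y_z\big).
\end{equation}
For $m=1$ it is the logarithmic propagator $\frac1{2\pi i}d\log\frac{z-w}{\bar z-w}$. Up to the normalization of $\hbar$, the star product of \cite{ARTW} is
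$$
f_1\star f_2=\sum_{N\geq0}\frac{\hbar^N}{N!}\int_{\HH^N}\langle\pi^{\ot N},f_1,f_2\rangle_{\om_1}\Big|_{\xi=0},
$$
where $f_1,f_2$ sit at the boundary points $0,1$.

Now exchange the roles of $x$ and $\xi$. Put $\om_m^t(z,w)=\om_m(w,z)$. For any $\pi\in\cP$ and $\eta_1,\eta_2\in V^*$, placed at $0$ and $1$, define
\begin{equation}\label{bN}
b_N(\pi)(\eta_1\ot\eta_2)=\frac1{N!}\int_{\HH^N}\langle\pi^{\ot N},\eta_1,\eta_2\rangle_{\om^t_m}\Big|_{x=0}\ \in\ \Lambda^2V^* .
\end{equation}
The formal series $b(\pi)=\sum_N b_N(\pi)$ deforms the exterior product $b_0$. We set
$$
Q_m(\pi)=\big(\ker b(\pi)\big)^\perp\subset V\ot V,
$$
using the pairing $\langle f_1\ot f_2,\eta_2\ot\eta_1\rangle=\langle f_1,\eta_1\rangle\langle f_2,\eta_2\rangle$.

\subsection{The Stokes formula}
We need configuration spaces of the half-plane modulo the affine group, and of the first quadrant modulo dilations. Their standard compactifications \cite{Ko1,CFFR} have charts indexed by trees of bubbles. Omit the bubbles which record collisions in the interior, and allow interior points of a common bubble to coincide. The result is a compact manifold with corners $\widehat C$. Its faces correspond to groups of points collapsing to the boundary.

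Call a closed form $\theta(z,w)$ {\em admissible} if it is smooth on $\widehat C$ away from the interior diagonal, and near that diagonal differs from $\frac1{2\pi i}d\log(z-w)$, written in the coordinate of the bubble, by a smooth form. The forms $\om_m$ and $\om^t_m$ are admissible. The next lemma is a variant of the regularized Stokes formula of \cite{ARTW}.

\subsubsection{\bf Lemma}\label{Stokes}
{\em For admissible $\theta$ the forms $\langle\pi^{\ot N},\dots\rangle_\theta$ are absolutely integrable over $\widehat C$ and over its faces. If $[\pi,\pi]=0$, the sum of their integrals over the faces of codimension one is zero.}

\begin{proof}
In a chart the form is a sum of smooth forms multiplied by products of forms $d\log(z_v-z_{v'})$. Such a product vanishes if its edges contain a cycle. Otherwise the differences $z_v-z_{v'}$ are part of a system of complex coordinates. This gives integrability. It also shows that the Stokes formula holds, with additional terms given by the residues along the diagonals $z_v=z_{v'}$.

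The form $\theta(z_v,z_{v'})-\theta(z_{v'},z_v)$ is smooth near the diagonal and changes sign when $v$ and $v'$ are exchanged. So it restricts to zero on the diagonal, and a double edge between $v$ and $v'$ has no residue. The two single edges contribute a merged vertex labelled by $\pm[\pi,\pi]=0$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}(ii)}
We adapt the argument of \cite{CFFR}. On the quadrant consider the dilation invariant admissible form
$$
\theta(z,w)=\frac1{2\pi i}\,d\left(\log\frac{(z-w)(\bar z+\bar w)}{(\bar z-w)(z+\bar w)}+\frac{2y_z}{|z|+|w|}\,P_m\Big(\frac{w+\bar w}{z+\bar w}\Big)\right).
$$
Substitution shows the following.
\begin{itemize}
\item[(a)] It vanishes when $z$ alone tends to the closed real half-axis, and when $w$ alone tends to the closed imaginary half-axis.
\item[(b)] It becomes $\om_1(z,w)$ when both points collapse to a point of the real axis. It becomes $\om_m^t(iz,iw)$ when both collapse to a point of the imaginary axis.
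\end{itemize}

Place $f_1,\dots,f_k\in\C[x]$ on the real axis and $\eta_1,\dots,\eta_l\in\C[\xi]$ on the imaginary axis, both numbered from the corner. Put
$$
J(f_1,\dots,f_k;\eta_1,\dots,\eta_l)=\sum_N\frac{\hbar^N}{N!}\int_{\widehat C}\langle\pi^{\ot N},f_1,\dots,f_k,\eta_1,\dots,\eta_l\rangle_\theta\Big|_{x=\xi=0}.
$$
We have $\int_0^\infty\theta(it,1)=-1$. Hence for linear $f,\eta$ we can write $J(f;\eta)=\pm\langle gf,\eta\rangle$ with $g\in1+\hbar\,\End(V)[[\hbar]]$.

Apply Lemma \ref{Stokes} with $k=l=2$ and linear $f_j,\eta_j$. Every variable $x$ and $\xi$ must be differentiated. Consider a collapsing group with $N'$ interior points.

Suppose it collapses to the real axis and contains $k'$ boundary points. By (a) the $2N'$ edges differentiating its $\xi$'s stay inside it. Its configuration space has dimension $2N'+k'-2$, so $k'=2$. By (b) these faces produce $f_1\star f_2$. In the same way the imaginary axis produces $b(\hbar\pi)(\eta_2\ot\eta_1)$.

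Suppose it collapses to the corner and contains $k'$ real and $l'$ imaginary points. By (a) no edge joins it to the other points. It therefore has $2N'+k'=2N'+l'$ edges, while the dimension is $2N'+k'+l'-1$. So $k'=l'=1$.

Altogether
$$
\langle gf_1,\eta_1\rangle\langle gf_2,\eta_2\rangle=\pm J(f_1\star f_2;\eta_1,\eta_2)\pm J\big(f_1,f_2;b(\hbar\pi)(\eta_2\ot\eta_1)\big).
$$
Thus $(g\ot g)R_\pi$ annihilates $\ker b(\hbar\pi)$. These two modules are direct summands of complementary ranks, so $(g\ot g)R_\pi=Q_m(\hbar\pi)$. \hfill$\square$

\section{\bf Forests and determinants}

In \S\S 3--4 the Jacobi identity is not used. We fix $m\geq6$ and one matrix entry of $b$, so that $b_N$ becomes a scalar polynomial of degree $N$ on $\cP$.

\subsection{Shells}
Put $q=2^{-1/(2m)}$ and $r(z)=4\min(|z|,|z-1|,|z|^{-1})$. Divide $\HH$ into the shells
$$
S_0=\{r\geq1\},\qquad S_j=\{q^j\leq r<q^{j-1}\}\quad(j\geq1).
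$$
For $j\geq1$ the shell $S_j$ consists of three half-annuli, one in each of the {\em ends} $0,1,\infty$. The {\em depth} of a configuration is the largest $j$ for which $S_j$ is occupied. Let $b_{N,T}$ be the part of the integral (\ref{bN}) over configurations of depth $T$. We study
$$
G(u,\pi)=\sum_{N\geq1}G_N(u,\pi),\qquad G_N(u,\pi)=\sum_{T\geq0}b_{N,T}(\pi)\,u^T .
$$
By Lemma \ref{Stokes} the series $G_N$ converges absolutely for $|u|\leq1$, and $G_N(1,\pi)=b_N(\pi)$.

\subsection{The forest expansion}\label{forest}
Label each interior vertex by a monomial $e_\nu$, and write the integrand of (\ref{bN}) as $\Theta\prod_vd\mu(z_v)$. From now on an edge $v\to v'$ carries $\om_m(z_v,z_{v'})$, differentiates an $x$ at $v$, and differentiates a $\xi$ at $v'$. We call the two factors $x$ of a label its {\em out-slots} and the two factors $\xi$ its {\em in-slots}. The {\em colour} of a slot is the index of its variable. An edge ending at $0$ or $1$ is a {\em leg}. Since we set $x=0$, every out-slot carries exactly one edge.

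Split every edge by (\ref{split}) into a {\em tree edge}, proportional to $d\log(z_v-z_{v'})$, and a {\em row}, proportional to $d\log y_v$. Tree edges lie in the span of $dz_1,\dots,dz_N$, and two rows with the same source are proportional. So in a nonzero term every vertex emits one tree edge and one row.

The forms $dz_v-dz_{v'}$ along a cycle sum to zero. Hence the tree edges form a forest directed towards $0$ and $1$, and then $\bigwedge(dz_v-dz_{v'})=\pm\bigwedge dz_v$. In particular there are one or two legs, and at most one of them is a row. The number of unused in-slots of interior vertices equals the number of legs.

Fix the forest with its slots, the leg which is a row if there is one, and the unused in-slots. There are at most
$$
2^N(2N+2)^N(N+1)(2N+1)^2\leq C^NN!
$$
choices. It remains to sum over the bijections between the other rows and the other in-slots. The operators $\p/\p\xi$ anticommute, so this sum is a determinant. Write $s_{vv'}=s(z_v,z_{v'})$. We have shown that $\Theta$ is a sum of at most $C^NN!$ terms, each of absolute value at most
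\begin{equation}\label{term}
\prod_{\text{tree edges}}\frac{|s_{vv'}|^m\,y_v}{|z_v-z_{v'}|}\ \cdot\prod_{\text{row legs}}|s_{vv'}|^m\ \cdot\ \big|\det\big(\epsilon\, s_{vv'}^m\big)\big| .
\end{equation}
The factor $\epsilon$ is $1$ if $v\neq v'$ and the colours of the two slots agree, and is $0$ otherwise.

\subsubsection{\bf Proposition}\label{PropA}
{\em There is an absolute constant $C_0$ such that
$$
|b_{N,T}(\pi)|\leq C_m(T+1)^2\,2^T\big(C_0\|\pi\|/\sqrt m\,\big)^N .
$$
Hence $G$ is holomorphic on $U_1=\{|u|<\tfrac12,\ \|\pi\|<\sqrt m/C_0\}$.}

\begin{proof}
We integrate (\ref{term}) over the configurations of depth at most $T$. For interior points we have $|s_{vv'}|=\rho(z_v,z_{v'})(y_v/y_{v'})^{1/2}$. Extract the factor $(y_v/y_{v'})^{m/2}$ from every edge between interior points. In the determinant this amounts to rescaling rows and columns.

{\em The extracted factors and the legs.} Every vertex has two out-slots and two in-slots, so most of the extracted factors cancel. What is left is a factor $y^{m/2}$ for each unused in-slot and a factor $y^{-m/2}$ for the source of each leg. In depth at most $T$ we have $y\leq4q^{-T}$ and $|z-t|\geq q^T/4$ for $t=0,1$. Also $|s(z,t)|=2y/|z-t|$ and $y\le|z-t|$. So these factors and the legs together contribute at most
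$$
C_m\,q^{-2mT}\prod_{\text{legs}}\Big(\frac{y}{|z-t|}\Big)^{m/2},\qquad\text{where } q^{-2mT}=2^T .
$$

{\em The determinant.} In $L^2((0,\infty),d\tau/\tau)$ consider the unit vectors
$$
k_z(\tau)=\Gamma(m)^{-1/2}(2y_z\tau)^{m/2}e^{i\tau z}.
$$
They satisfy $\langle k_w,k_z\rangle=s(z,w)^m(y_w/y_z)^{m/2}$. Choose further orthonormal vectors $\varepsilon_v$ for the vertices and $\varepsilon_\alpha$ for the colours. The rescaled matrix, including the factors $\epsilon$, consists of the scalar products of the vectors $(k_{z_{v'}}\oplus-\varepsilon_{v'})\ot\varepsilon_\beta$ with the vectors $(k_{z_v}\oplus\varepsilon_v)\ot\varepsilon_\alpha$. Gram's inequality $|\det\langle a_j,a'_l\rangle|\leq\prod\|a_j\|\prod\|a'_l\|$ bounds its determinant by $2^N$.

{\em The forest.} Since $y_v\leq|z_v-\bar z_{v'}|$, a rescaled tree edge between interior points is at most $\rho^m/\delta$. Integrate over the vertices, starting from the leaves. By (\ref{small}) each vertex gives $C/\sqrt m$, except for the one or two vertices whose tree edge is a leg. For these, polar coordinates about $t$ give $\int(y/|z-t|)^{m/2}d\mu\leq C_m(T+1)$.

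Finally, the number of terms is at most $C^NN!$, the factor $N!$ cancels with the one in (\ref{bN}), and the sum over monomial labels gives $\|\pi\|^N$.
\end{proof}

\section{\bf A transfer operator}

\subsection{Blocks and gaps}
Expand $\pi^{\ot N}$ in monomials. For each shell $S_j$ let $\bn_j\in\N^M$ record how many of its points carry each label $e_\nu$.

A {\em block} is a non-empty finite sequence of nonzero multi-indices. An {\em initial block} is a sequence $(\bn_0,\bn_1,\dots,\bn_l)$ with $l\geq0$, in which only $\bn_0$ may be zero. For a block $B$ of either kind, let $N(B)$ be its number of points and $|B|$ its number of shells other than $S_0$. Let $\pi^B=\prod\pi^{\bn_j}$. Note that $|B|\leq N(B)$.

The sequence $(\bn_0,\dots,\bn_T)$ of a configuration decomposes uniquely as
$$
(B_0,g_1,B_1,\dots,g_p,B_p),\qquad T=\sum|B_j|+\sum g_j .
$$
Here $B_0$ is an initial block, $B_1,\dots,B_p$ are blocks, and $g_j\geq1$ is the length of a gap of empty shells. Put
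$$
\la_j=q^{g_j},\qquad \kappa_j=q^{|B_0|+\dots+|B_{j-1}|}\la_1\cdots\la_j .
$$
For $j\geq1$ write a point of $B_j$ as $\kappa_j\zeta$, as $1+\kappa_j\zeta$, or as $\zeta/\kappa_j$, according to its end. The domain of $\zeta$ depends only on $B_j$. The configurations of the given type contribute
$$
u^T\,\pi^{B_0}\cdots\pi^{B_p}\ I(B_0,\dots,B_p;\la_1,\dots,\la_p)
$$
to $G$, where $I$ is $\prod_j(\bn_j!)^{-1}$ times the integral over these domains.

We now let the $\la_j$ be complex, with $|\la_j|\leq q^{1/2}$. The form $\om_m$ is a rational expression in $z,\bar z,w$. We substitute in it $Z=\kappa_j\zeta$ for $z$ and $Z^*=\kappa_j\bar\zeta$ for $\bar z$, and likewise in the other two ends. The points of $B_0$ stay fixed.

By a {\em piece} we mean the region of $B_0$, or one of the three half-annuli of a block $B_j$ with $j\geq1$. If both endpoints of an edge lie in one piece, its form does not depend on $\la$. Points in different pieces are {\em separated} in the following sense. There is $t\in\{0,1\}$ such that one of them is closer to $t$ than the other by a factor at most $q^{1/2}$, whichever of the coordinates $Z,Z^*$ is used. Inside one end this is ensured by the gap, and for different ends it follows from the choice of $r(z)$.

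By separation, $s$ and $(1-s)^{-1}$ are holomorphic in $\la$ on the closed polydisc for an edge between different pieces. The same is true for legs. Hence the integrand of $I$ is holomorphic in $\la$. Let
$$
c(B_0,k_1,B_1,\dots,k_p,B_p)
$$
be the integral of its Taylor coefficient of $\la_1^{k_1}\cdots\la_p^{k_p}$.

\subsubsection{\bf Lemma}\label{Cauchy}
{\em These integrals converge absolutely. There is $C_1=C_1(m,n)$ such that
$$
|c(B_0,k_1,\dots,k_p,B_p)|\leq C_1^{N+1}q^{-(k_1+\dots+k_p)/2},\qquad N=\sum N(B_j).
$$
For $|\la_j|\leq q$ the integral $I$ is the sum of the power series with coefficients $c$.}

\begin{proof}
By Cauchy's formula it suffices to bound the $L^1$-norm of the integrand of $I$ by $C_1^{N+1}$ on the torus $|\la_j|=q^{1/2}$. We compare with the real configuration $(z_v)$ obtained for $\la_j=q^{1/2}$. It has depth at most $2N$. On each piece, $Z$ and $Z^*$ are obtained from $z$ and $\bar z$ by one and the same rotation of $\C$. So $|dZ|=|dz|$ and $|Z-Z^*|=2y$.

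The expansion of \S\ref{forest} is algebraic and remains valid. The distances $|Z_v-Z_{v'}|$ and $|Z_v^*-Z_{v'}|$ agree with $|z_v-z_{v'}|$ and $|\bar z_v-z_{v'}|$ inside a piece. For different pieces, and for legs, they agree up to a factor $C_m$ by separation. So the tree edges and legs satisfy their previous bounds, with an extra factor $C_m$ each.

For the determinant we need a new Gram representation. Let $\Delta_z$ be the Euclidean disc with centre $z$ and radius $\varepsilon y_z$. Thicken each piece by these discs. For small $\varepsilon=\varepsilon(m)$ the thickened pieces are still disjoint and separated, with the factor $q^{1/4}$. Let $\Omega\subset\HH$ be their union, and extend $Z^*(z)$ to each of them as an affine function of $\bar z$. Put
$$
h_{v'}(z)=(y_zy_{v'})^{m/2}\big(Z_{v'}-Z^*(z)\big)^{-m},\qquad z\in\Omega .
$$
Up to row factors of modulus $2^m$, the rescaled matrix has entries $\epsilon\,h_{v'}(z_v)$. We have $|h_{v'}|\leq C_m\rho(\cdot,z_{v'})^m$, so $h_{v'}$ has norm at most $C_m$ in $L^2(\Omega,d\mu)$. The function $y^{-m/2}h_{v'}$ is antiholomorphic. By the mean value property,
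$$
h_{v'}(z_v)=\int_\Omega h_{v'}\,k_v\,d\mu,\qquad k_v(z)=\frac{y_z^2\,(y_v/y_z)^{m/2}}{\mathrm{area}(\Delta_{z_v})}\,1_{\Delta_{z_v}}(z).
$$
The vectors $k_v$ also have norm at most $C_m$. Insert the factors $\epsilon$ by auxiliary orthonormal vectors as before. Gram's inequality then bounds the determinant by $C_m^N$.

The proof of Proposition \ref{PropA}, with $T\leq2N$, now gives the bound $C_m^{N+1}N!$ for each assignment of labels, even when all points range over all pieces. The integral $I$ is $1/N!$ times a sum over at most $M^N$ such assignments, integrated over subsets of this region.
\end{proof}

\subsection{Finite rank across a gap}
Call a sequence $h=(B_0,k_1,\dots,B_{j-1},k_j)$ a {\em head}, and a sequence $\sigma=(B_j,k_{j+1},\dots,k_p,B_p)$ a {\em tail}. Each head defines a function $\phi_h(\sigma)=c(h,\sigma)$ on the set of all tails.

\subsubsection{\bf Lemma}\label{rank}
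{\em For each $k$, the functions $\phi_h$ for all heads with last entry $k$ span a finite-dimensional space $Y_k$.}

\begin{proof}
Call the vertices of the head {\em outer}. Call those of the tail, together with the boundary points $0,1$, {\em inner}. Write the inner points as $\kappa\zeta$, $1+\kappa\zeta$ or $\zeta/\kappa$, with $\kappa=\kappa_j$. Then $\zeta$ depends only on the variables of the tail, and $\kappa/\la_j$ depends only on those of the head.

Write $D_{\om^t_m}=D_{\rm out}+D_{\rm in}+D'$. Here $D_{\rm out}$ consists of the edges between outer vertices, and $D_{\rm in}$ of the edges between inner vertices of the same end. These two terms depend only on the head and only on the tail, respectively. Expand $D'=\sum_{l\geq0}\kappa^lD'_l$.

For an edge between an inner and an outer vertex, the coefficient of $\kappa^l$ in $\om_m$ is a finite sum of products of a form in one endpoint and a form in the other. These forms depend only on $l$, on the end, and on the direction of the edge. So $D'_l$ is a sum of products of an operator on the outer vertices and an operator on the inner ones. The number of summands is bounded in terms of $l$ and $n$, independently of the number of vertices. Edges between different inner ends only add an operator on the inner vertices.

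At $\kappa=0$ the form of an edge of $D'$ does not depend on the position of its target. It survives only if the source is outer and the target is in the inner end $0$ or $1$, or if the source is in the inner end $\infty$. Hence $D'_0$ is a sum of at most $4n$ products, each containing a factor $\sum_{v'}\p/\p\xi_\alpha^{(v')}$. These factors have square zero, so $e^{D'_0}$ also has a bounded number of terms.

Setting $x=0$ leaves elements of the finite-dimensional algebra $\C[\xi]$. It follows that the coefficient of $\la_j^k$ in the integrand has the form
$$
\sum_{\gamma=1}^{d}L_\gamma(\text{head variables})\,L'_\gamma(\text{tail variables}),
$$
with the same $d=d(k,m,n)$ for all heads and tails. The number $c(h,\sigma)$ is obtained by integrating this expression over the positions and by taking Cauchy integrals in the remaining $\la$'s. These are absolutely convergent integrals over a product of a head domain and a tail domain. By multilinearity, a minor of size $d+1$ of the matrix $(c(h,\sigma))$ is an integral of minors of the integrand. These vanish, so $\dim Y_k\leq d$.
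\end{proof}

\subsubsection{\bf Proposition}\label{PropB}
{\em There is $\varepsilon_1=\varepsilon_1(m,n)>0$ such that $G$ continues meromorphically to
$$
U_2=\{(u,\pi):\ \|\pi\|\max(1,|u|)<\varepsilon_1\}.
$$
Each $G_N$ continues meromorphically to all $u\in\C$.}

\begin{proof}
Summing over the length of a gap replaces $\la^k$ by
$$
E_k(u)=\sum_{g\geq1}u^gq^{gk}=\frac{uq^k}{1-uq^k}.
$$
Thus, for $|u|<1$ and small $\pi$,
\begin{equation}\label{words}
G=\sum c(B_0,k_1,\dots,k_p,B_p)\prod_{j=0}^p\pi^{B_j}u^{|B_j|}\prod_{j=1}^pE_{k_j}(u).
\end{equation}
Only finitely many sequences of blocks contribute to a given $G_N$. Since $E_k(u)=O(q^k)$ locally uniformly in $u$, Lemma \ref{Cauchy} gives the second claim.

Give a tail $\sigma$ the weight $C_1^{N(\sigma)}q^{-\sum k_j/2}$. Consider the Banach space of functions on tails which are bounded relative to this weight. By Lemma \ref{Cauchy} it contains all $\phi_h$; let $X$ be their closed span. The shifts
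$$
(T_{B,k}\phi)(\sigma)=\phi(B,k,\sigma)
$$
have norm at most $C_1^{N(B)}q^{-k/2}$ and send $\phi_h$ to $\phi_{(h,B,k)}$. By Lemma \ref{rank}, $T_{B,k}$ maps $X$ into $Y_k$. Define
$$
K=\sum_kE_k(u)\sum_B\pi^Bu^{|B|}\,T_{B,k},\qquad
\psi=\sum_kE_k(u)\sum_{B_0}\pi^{B_0}u^{|B_0|}\phi_{(B_0,k)},
$$
and $\ell(\phi)=\sum_B\pi^Bu^{|B|}\phi(B)$. Take $\varepsilon_1=1/(4C_1)$. On $U_2$ the sums over blocks converge in norm, because
$$
\max(1,|u|)\sum_{\bn\neq0}C_1^{|\bn|}|\pi^\bn|\leq\frac{\max(1,|u|)\,C_1\|\pi\|}{1-C_1\|\pi\|}<\frac13 .
$$
Formula (\ref{words}) becomes
$$
G=G^0+\ell\big((1-K)^{-1}\psi\big),
$$
where $G^0$, the sum of the terms with $p=0$, is holomorphic on $U_2$.

Fix $\varrho>1$ and restrict to $|u|<\varrho$, $\|\pi\|<\varepsilon_1/\varrho$. Write $K=K'+K''$, where $K'$ is the sum over $k<k_0$. For large $k_0$ the operator $K''$ is holomorphic and has norm less than $\frac12$. The operator $K'(1-K'')^{-1}$ is meromorphic, with values in the finite-dimensional space $Y=\sum_{k<k_0}Y_k$. We have
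$$
1-K=\big(1-K'(1-K'')^{-1}\big)(1-K'').
$$
The first factor is inverted by Cramer's rule on $Y$. Its determinant is meromorphic and equals $1$ at $\pi=0$. So $G$ is meromorphic on each of these sets, and they cover $U_2$.
\end{proof}

\section{\bf Continuation to all values of the Planck constant}

\subsection{Proof of Theorem \ref{ThmB}(i)}
We use two classical results \cite{JP}. By Levi's theorem, a meromorphic function on a domain in $\C^d$ extends meromorphically to its envelope of holomorphy. The envelope of a complete Reinhardt domain is its logarithmically convex hull.

The domains $U_1$ and $U_2$ are complete Reinhardt domains, and their intersection is connected. By Propositions \ref{PropA} and \ref{PropB}, $G$ is meromorphic on $U_1\cup U_2$. In the coordinates $(\log|u|,\log|\pi_\nu|)$ the domain $U_2$ contains a ray in the direction $(1,-1,\dots,-1)$. An open convex set which contains a ray is stable under translation along that ray. So the hull contains $(tu,\pi/t)$ whenever $(u,\pi)\in U_1$ and $t\geq1$. Taking $u=1/t$ with $t$ slightly larger than $2$, we see that $G$ is meromorphic in a neighbourhood of
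$$
\{1\}\times\{\|\pi\|<c\sqrt m\},\qquad c=1/(2C_0).
$$

It remains to show that $G$ can be restricted to $u=1$, and to identify the restriction. Each $G_N$ is meromorphic in $u$ and bounded on $|u|<1$. So it is holomorphic at $u=1$, where its value is $b_N$. Near $(1,0)$ write $G=F_1/F_2$ with holomorphic $F_1,F_2$. For $u<1$ close to $1$, the series (\ref{words}) converges for small $\pi$. Therefore $F_1=F_2\sum G_N$ as a power series in $\pi$ for such $u$, and hence in the ring $\C[[u-1,\pi]]$.

This ring is faithfully flat over the ring of convergent series. So $F_2$ divides $F_1$ in the latter. Thus $G$ is holomorphic at $(1,0)$, and $G(1,\pi)=\sum_{N\geq1}b_N(\pi)$ near $\pi=0$. In particular the polar set of $G$ does not contain $\{u=1\}$, and $G(1,\cdot)$ is meromorphic on the ball.

This applies to every matrix entry of $b$. As $b(0)$ is surjective, $Q_m=(\ker b)^\perp$ is meromorphic on the ball and holomorphic at $0$. \hfill$\square$

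\subsection{Proof of Theorem \ref{ThmA}}\label{glue}
Fix a Poisson structure $\pi\neq0$. A meromorphic map from a disc to $\Gr$ is holomorphic. So Theorem \ref{ThmB} gives holomorphic curves $\hbar\mapsto Q_m(\hbar\pi)$ on arbitrarily large discs, all formally conjugate to $R_\pi$. We assemble them by Galois cohomology.

Let $\mathbb K$ be the field of meromorphic functions on $\C$, embedded in $\mathbb K_0=\C((\hbar))$. We use the following facts.
\begin{itemize}
\item[(1)] Both fields have cohomological dimension at most $1$. For $\mathbb K$ this is a theorem of M.~Artin \cite[Proposition 3.7]{Gu}.
\item[(2)] Over a field $L$ of characteristic zero and cohomological dimension at most $1$, every homogeneous space of a connected linear algebraic group has a rational point. For every linear algebraic group $\Gamma$ the map $H^1(L,\Gamma)\to H^1(L,\pi_0\Gamma)$ is bijective. These results are due to Steinberg and Springer \cite[III.2.3--2.4]{Se}.
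\item[(3)] For a finite group scheme $F$ over $\mathbb K$, the map $H^1(\mathbb K,F)\to H^1(\mathbb K_0,F)$ is surjective.
\end{itemize}
To see (3), recall that finite extensions of $\mathbb K$ correspond to finite branched covers of $\C$ \cite[\S 8]{Fo}. So $F$ is a local system on $\C\setminus S$ for some closed discrete set $S\ni0$. The group $\pi_1(\C\setminus S)$ is free, with a basis containing a loop around $0$. The value of a cocycle on this loop can therefore be prescribed arbitrarily.

Let $\mathcal X\subset\Gr$ be the smallest closed $GL_n$-stable subvariety, defined over $\C$, which contains the $\mathbb K_0$-point $R_\pi$. It is irreducible. By Rosenlicht's theorem \cite{Rs}, a dense stable open subset $\mathcal X^\circ$ has a geometric quotient $\mathcal Y$, with $\C(\mathcal Y)=\C(\mathcal X)^{GL_n}$. By minimality, $R_\pi$ lies in $\mathcal X^\circ$, and every invariant rational function $f$ is defined at $R_\pi$.

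The Laurent series $f(R_\pi)$ equals $f(Q_m(\hbar\pi))$ for every $m$. It is thus the expansion of a function meromorphic on all of $\C$. Hence $R_\pi$ lies over a $\mathbb K$-point of $\mathcal Y$. The fibre $\mathcal O$ over this point is a homogeneous space of $GL_n$ defined over $\mathbb K$.

By (1) and (2), $\mathcal O$ has a $\mathbb K$-point; let $\Gamma$ be its stabilizer. For $L=\mathbb K$ and $L=\mathbb K_0$, Hilbert's Theorem 90 and (2) give
$$
\mathcal O(L)/GL_n(L)=H^1(L,\Gamma)=H^1(L,\pi_0\Gamma).
$$
By (3) there is a point $R'\in\mathcal O(\mathbb K)$ with $R'=g_1R_\pi$ for some $g_1\in GL_n(\mathbb K_0)$. Truncating $g_1$ at high order, we find $g_2\in GL_n(\C(\hbar))$ with $g:=g_2^{-1}g_1\in1+\hbar\,\End(V)[[\hbar]]$. Then $R=g_2^{-1}R'$ is a $\mathbb K$-point of $\Gr$, that is, a holomorphic map $\C\to\Gr$. Its expansion at $0$ is $(g\ot g)R_\pi$. \hfill$\square$

\subsubsection{\bf Corollary}\label{Cor}
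{\em Let $A_\hbar=T(V)/(R(\hbar))$, with $R$ as in Theorem \ref{ThmA}.
\begin{itemize}
\item[(i)] Two choices of $R$ give isomorphic algebras $A_\hbar$ for all $\hbar$ outside a discrete set.
\item[(ii)] For all but countably many $\hbar\in\C$ the algebra $A_\hbar$ is Koszul, with Hilbert series $(1-t)^{-n}$.
\item[(iii)] If the algebras $A_\hbar$ sweep out an algebraic curve of isomorphism classes, that is, if $\dim\mathcal Y=1$, then this curve is rational or elliptic.
\end{itemize}}

\begin{proof}
If a holomorphic curve lies in a constructible set as a $\mathbb K_0$-point, then it lies in that set for all $\hbar$ outside a discrete set. For (i), apply this to the set of conjugate pairs in $\Gr\times\Gr$. For (ii), recall that the algebra over $\mathbb K_0$ has the stated properties \cite[\S 2.3]{Ko3}. They amount to countably many constructible conditions. In (iii) we have a non-constant holomorphic map from $\C$ to the smooth projective model of $\mathcal Y$, so Picard's theorem applies.
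\end{proof}

\subsection{Open problems}\label{open}
Other universal formality morphisms, including the harmonic one, differ from the logarithmic one by the action of the Grothendieck--Teichm\"uller group \cite{Do}. Theorem \ref{ThmA} therefore carries over to them whenever this action changes $\hbar\pi$ only by a formal linear change of coordinates. Whether this always happens is another question of \cite[\S 2.3]{Ko3}, which we do not address. It would also be interesting to determine the order of growth of the entire curve $R$, and to decide whether it satisfies an algebraic differential equation, as exponentials and theta functions do.

\end{document}
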